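\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\ind}{index}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Per}{Per}

\title{Minimal hypersurfaces that intersect all others}
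\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed connected Riemannian manifold of dimension $3\le n+1\le 6$ contains infinitely many connected closed embedded minimal hypersurfaces, each of which intersects every closed minimal hypersurface in the manifold. No curvature or genericity assumption is made. Counted with multiplicity, these hypersurfaces realize the volume spectrum asymptotically. Each one of them meets the span of every nontrivial min-max family.
\end{abstract}

\maketitle

\section{Introduction}

Every closed Riemannian manifold of dimension $3\le n+1\le 7$ contains infinitely many closed embedded minimal hypersurfaces \cite{MN,So1}, and for a generic metric their union is dense \cite{IMN}. For a fixed metric, much less is known about where these hypersurfaces lie.

The classical result on this question is Frankel's theorem \cite{Fr}: in positive Ricci curvature, any two closed minimal hypersurfaces intersect. Without a curvature assumption, the picture is governed by stable minimal hypersurfaces, which act as barriers. The usual way to deal with them is to cut the manifold along them and work in one of the pieces. This never produces a hypersurface that passes from one piece to another.

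We show that min-max with many parameters produces hypersurfaces that cross all of these barriers at once. As a result, every metric has minimal hypersurfaces for which the conclusion of Frankel's theorem holds.

\subsection{Previous work}
The following results are closest to ours.
\begin{itemize}
\item \cite{MN}: If all closed embedded minimal hypersurfaces of $(M,g)$ intersect each other, then each term $\omega_p$ of the volume spectrum is an integer multiple of the area of a connected one. Marques and Neves combine this with a Lyusternik--Schnirelmann argument and a count of multiples to obtain infinitely many.
\item \cite{So1}: Song removes this hypothesis by cutting along stable hypersurfaces and attaching cylindrical ends. The resulting hypersurfaces lie in the interior of one piece.
\item \cite{Mon,CL,So2,St}: These papers produce a minimal hypersurface meeting a given region, provided the region carries a min-max problem of its own. In the sharp form due to Stryker \cite{St}, if the width of a family $\Phi_0$ of boundaries exceeds the areas of the members that are held fixed, then some minimal hypersurface meets the \emph{span} of $\Phi_0$, the closure of the set it sweeps out. We call such a family \emph{nontrivial}. The hypersurface depends on $\Phi_0$.
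\item \cite{IMN,MNS,CM}: For generic metrics, minimal hypersurfaces are dense and equidistribute on average, and there are connected ones of arbitrarily large area. The last result uses Zhou's multiplicity one theorem \cite{Zh}.
\end{itemize}

A thin neighborhood of a strictly stable hypersurface is mean convex, so the localization results above give no reason for any other hypersurface to enter it. This leaves some basic questions for an arbitrary metric.
\begin{itemize}
\item \emph{Is every stable minimal hypersurface crossed by another minimal hypersurface?}
\item \emph{Can one connected minimal hypersurface be localized at the spans of several families simultaneously?}
\item \emph{Does any form of Frankel's theorem survive without a curvature assumption?}
\end{itemize}

\subsection{A Frankel property for every metric}
Our main theorem gives a positive answer to each question. We write $\omega_p(g)$ for the volume spectrum. By the Weyl law \cite{LMN}, $\omega_p(g)p^{-1/(n+1)}$ has a positive finite limit.

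\begin{theorem}\label{thm:main}
Let $(M^{n+1},g)$ be closed and connected, with $3\le n+1\le 6$. There is a constant $C$ such that, for every sufficiently large $p$, there are a connected closed embedded minimal hypersurface $\Sigma_p\subset M$ and a positive integer $m_p$ satisfying
\begin{itemize}
\item $\Sigma_p\cap\Gamma\ne\varnothing$ for every closed embedded minimal hypersurface $\Gamma\subset M$,
\item $\ind(\Sigma_p)\le p$,
\item $\omega_{p-k}(g)\le m_p\cH^n(\Sigma_p)\le\omega_p(g)$ for some $k\le Cp^{1/(n+1)}$.
\end{itemize}
In particular, $m_p\cH^n(\Sigma_p)/\omega_p(g)\to1$.
\end{theorem}

To our knowledge, the existence of one hypersurface with the first property is new even for generic metrics. We do not prove that $m_p=1$, but we can still count these hypersurfaces.

\begin{theorem}\label{thm:count}
Let $(M,g)$ be as in Theorem \ref{thm:main}. There is $c>0$ such that, for all large $A$, at least $cA^n$ distinct connected closed embedded minimal hypersurfaces of area at most $A$ intersect every closed embedded minimal hypersurface of $M$.
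\end{theorem}

Thus every closed embedded minimal hypersurface, stable or not, is crossed by infinitely many others. The hypersurfaces that \cite{So1} finds after cutting are disjoint from the cut, so none of them is counted here.

\begin{remark}
The restriction to $n+1\le6$ rather than $n+1\le7$ enters only through the stable Bernstein theorem in $\R^{n+1}$ (Lemma \ref{lem:curv}). Given that theorem in $\R^7$, the proofs apply without change when $n+1=7$. We treat only closed manifolds. In particular, we do not settle whether every complete manifold of finite volume contains infinitely many embedded minimal hypersurfaces of finite area.
\end{remark}

\subsection{Simultaneous localization}
A single one of our hypersurfaces is localized at all of the regions considered in \cite{St}, though not with the area and index bounds that \cite{St} obtains for an individual region.

\begin{corollary}\label{cor:loc}
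The hypersurfaces $\Sigma$ in Theorems \ref{thm:main} and \ref{thm:count} can be chosen so that
\begin{itemize}
\item $\Sigma$ meets the span of every nontrivial family,
\item $\Sigma$ meets the support of every nonzero stationary $n$-varifold, and hence every closed immersed minimal hypersurface,
\item $H_n(M\setminus\Sigma;\Z/2)=0$, and $H_1(\Sigma;\Z/2)\to H_1(M;\Z/2)$ is surjective.
\end{itemize}
\end{corollary}

\subsection{Sketch of the proof of Theorem \ref{thm:main}}
Fix a large area level $a$ and a strictly stable hypersurface $S$. A $C^1$-small change of metric makes a thin slab next to $S$ foliated by minimal leaves. A much smaller change creates many disjoint mean concave layers inside the slab, which we call \emph{traps}. Suppose a minimal hypersurface of area at most $a$ meets every trap. It cannot contain a leaf in each one, because there are too many. By the maximum principle it must run out of the slab, and in the limit it crosses $S$. The slab is an infinitesimal version of the cylinder in \cite{So1}, used for the opposite purpose.

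To meet every trap we use the Allen--Cahn equation. Each trap carries a subsolution. The set $Y$ of functions $u$ for which $u$ or $-u$ lies above one of these subsolutions is invariant under the parabolic flow, and we perform min-max relative to $Y$. This idea comes from the theory of sign-changing solutions (see for example \cite{BLW}).

The relative problem is nontrivial if $Y$ has smaller cohomological index than the sublevel set of the energy at level $a$, whose index is of order $a^{n+1}$. The key estimate is that the part of $Y$ below level $a$ has index $O(a)$, \emph{however many traps there are}. The reason is that stable hypersurfaces have bounded curvature, so each trap cuts across one of finitely many fixed boxes. A function of energy $a$ changes sign only $O(a)$ times along the traps in a box, so $O(a)$ moments detect it. This uniformity lets us treat all barriers at once.

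\section{Setup and Notation}\label{sec:setup}
Throughout, $(M^{n+1},g)$ is closed and connected, with $3\le n+1\le6$. Unless we say otherwise, minimal hypersurfaces are smooth, closed, embedded and nonempty. The index is taken with respect to normal vector fields. Homology and \v{C}ech cohomology have coefficients in $\Z/2$. A boundary component of a compact domain is \emph{strictly mean convex} (resp.\ \emph{concave}) if its mean curvature vector is nowhere zero and points into (resp.\ out of) the domain.

\begin{definition}
For a smooth metric $h$, let $\cM(h,a,p)$ be the set of nonzero varifolds $\sum m_i|\Sigma_i|$ of mass at most $a$, where the $m_i$ are positive integers and the $\Sigma_i$ are disjoint connected $h$-minimal hypersurfaces, each of index at most $p$.
\end{definition}

\begin{lemma}\label{lem:curv}
A two-sided stable minimal immersion $\Sigma^n\to(M,h)$, compact and possibly with boundary, satisfies
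\[ |A_\Sigma|\min\{1,\operatorname{dist}_\Sigma(\cdot,\partial\Sigma)\}\le C. \]
The constant depends only on $g$ and on bounds for $\|h\|_{C^2(g)}$ and $\|h^{-1}\|_{C^0(g)}$.
\end{lemma}
\begin{proof}
Complete two-sided stable minimal immersions into $\R^{n+1}$ are flat for $n+1=3$ \cite{dCP,FCS,Po}, $n+1=4$ \cite{ChL}, $n+1=5$ \cite{CLMS} and $n+1=6$ \cite{Maz}. The estimate follows by the standard blow-up argument. A $C^2$ bound on $h$ suffices, because the minimal surface equation then has Lipschitz coefficients and Schauder theory gives $C^{2,\alpha}$ bounds.
\end{proof}

A metric is \emph{bumpy} if no closed immersed minimal hypersurface has a nonzero Jacobi field. Bumpy metrics are $C^\infty$ dense \cite{W1}.

\begin{lemma}\label{lem:compact}
Let $V_i\in\cM(h_i,a,p)$. Suppose that either
\begin{enumerate}
\item[(i)] $h_i\to h$ smoothly, or
\item[(ii)] $h_i=e^{2f_i}h$, where the $f_i$ tend to zero in $C^1$, are bounded in $C^2$, and are supported in shrinking neighborhoods of a stable $h$-minimal hypersurface $T$.
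\end{enumerate}
Then a subsequence converges to some $V\in\cM(h,a,p)$. The supports converge in the Hausdorff distance, and as $C^2$ graphs away from finitely many points. Moreover, $\cM(h,a,p)$ is finite if $h$ is bumpy.
\end{lemma}
\begin{proof}
Case (i) and the finiteness statement follow from \cite[Theorems 2.3 and A.6]{Sh}. In case (ii) we follow the same argument. The $h$-mean curvature of $V_i$ tends to zero uniformly. So a subsequential limit $V$ is stationary, and the monotonicity formula gives Hausdorff convergence and bounds the number of components of $V_i$.

By the index bound, after passing to a subsequence, every point outside a finite set $\mathcal Y$ has a neighborhood in which all $V_i$ are stable. By Lemma \ref{lem:curv}, the convergence is graphical in $C^2$ off $\mathcal Y$, and $\spt V\setminus\mathcal Y$ is smooth and embedded.

Let $\Sigma$ be a component of $\spt V\setminus\mathcal Y$. If $\Sigma\subset T$, then $\Sigma$ is stable. Otherwise $\cH^n(\Sigma\cap T)=0$ by unique continuation. The curvatures of the $h_i$ are bounded and agree with that of $h$ outside shrinking neighborhoods of $T$. Hence the index forms converge on compact subsets of $\Sigma$, by dominated convergence, and $\Sigma$ has index at most $p$. For the same reason the total index of $\spt V\setminus\mathcal Y$ is finite. So it is stable in a punctured neighborhood of $\mathcal Y$, and the punctures are removable by \cite{SS}, as in \cite{Sh}.
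\end{proof}

\begin{definition}[Walls]
A \emph{side} of a connected $g$-minimal hypersurface $S$ is a component $\hat S$ of its unit normal bundle. We view $\hat S$ as a two-sided immersion that covers $S$ once or twice. We call $S$ a \emph{wall} if its sides are stable.
\end{definition}

Each side of a connected minimal hypersurface has a foliation by \emph{leaves} $S_t$, $t\in(0,t_0]$. These are graphs of positive functions on $\hat S$ that decrease to zero as $t\to0$, and the mean curvature of each leaf is either identically zero or nowhere zero. One uses the first eigenfunction of the Jacobi operator if the first eigenvalue is nonzero, and the implicit function theorem otherwise (see \cite{So1}). The side is \emph{contracting} if it has such a foliation in which every mean curvature vector points strictly towards $S$. By the maximum principle, a contracting side is stable.

\begin{lemma}\label{lem:countable}
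Only countably many walls have a contracting side.
\end{lemma}
\begin{proof}
By the maximum principle, each contracting side has a $\delta>0$ such that no minimal normal graph over $S$ of $C^1$ norm less than $\delta$ enters that side. If the lemma fails, one value of $\delta$ works for uncountably many walls. By separability, a sequence of them $S_i\neq S$ converges smoothly, together with the chosen sides, to another one $S$. For large $i$, neither of $S_i$ and $S$ enters the chosen side of the other. This forces $S_i=S$.
\end{proof}

\begin{definition}[Boxes]
A \emph{box} is a smoothly embedded copy of $D^n\times[-1,1]$ in $M$, with coordinates $(y,z)$. Its \emph{bottom} and \emph{top} are $\{z=-1\}$ and $\{z=1\}$. By Lemma \ref{lem:curv}, the second fundamental forms of all walls have a common bound. Since the unit tangent bundle is compact, we can fix finitely many boxes with the following property: for each wall $S$, one of the boxes meets $S$ in a set containing, as an open and closed subset, the graph of a smooth function $w:D^n\to(-\frac12,\frac12)$. From now on, a box means one of these.
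\end{definition}

\begin{definition}[Thin neighborhoods]\label{def:thin}
A closed tubular neighborhood $U$ of a wall $S$ is \emph{thin} if there are a box, a function $w$ as above, and $\eta\in(0,\frac12)$ such that $S$ meets the layer $\{|z-w(y)|\le\eta\}$ exactly in the graph of $w$, and $U$ misses $\{|z-w(y)|=\eta\}$. All sufficiently small tubular neighborhoods of a wall are thin.
\end{definition}

\begin{definition}[Screens and traps]
A \emph{screen} is a compact connected set $Z\subset D^n\times(-1,1)$ in a box that meets every path in the box from the bottom to the top. Its \emph{height} $\tau(Z)$ is the volume of the component of its complement in the box that contains the bottom.

A \emph{trap} for a metric $h$ is a compact connected domain with nonempty, smooth, strictly mean concave boundary that contains a screen in its interior.
\end{definition}

We will use the Phragm\'en--Brouwer property of the ball: if a compact subset of $D^n\times(-1,1)$ separates the bottom from the top, then one of its components is a screen.

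\begin{lemma}\label{lem:order}
Disjoint screens $Z,Z'$ in the same box have different heights. If $\tau(Z)<\tau(Z')$, then every vertical segment, traversed upwards from the bottom, meets $Z$ before it meets $Z'$.
\end{lemma}
\begin{proof}
Let $O$ and $O'$ be the components of the complements of $Z$ and $Z'$ that contain the bottom. Suppose $Z\not\subset O'$ and $Z'\not\subset O$. By connectedness, $O'$ misses $Z$ and $O$ misses $Z'$, so $O=O'$. The frontier of this set then lies in $Z\cap Z'=\varnothing$, which is impossible. So we may assume $Z\subset O'$.

Follow a vertical segment down from the top to its first point in $Z\cup Z'$. This point is not in $Z$, since the top is not in $O'$. Hence $Z'$ is joined to the top in the complement of $Z$, so $Z'\cap O=\varnothing$. It follows that $\overline O\subset O'$, and the inclusion is strict because the box is connected. This gives both assertions.
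\end{proof}

\section{Min-Max Relative to Traps}\label{sec:traps}
Let $W(u)=\frac14(1-u^2)^2$ and $\sigma=\int_{-1}^1\sqrt{2W}$. On $X=W^{1,n+2}(M)\subset C^0(M)$ we consider the energy
\[ E_{h,\eps}(u)=\frac1\sigma\int_M\Big(\frac\eps2|\nabla u|_h^2+\frac{W(u)}\eps\Big)\,d\mathrm{vol}_h . \]
Its critical points solve $\eps^2\Delta_hu=W'(u)$. For a compact symmetric set $A\subset X\setminus\{0\}$, let $\bar A=A/\{\pm1\}$, and let $\lambda\in H^1(\bar A)$ be the class of the double cover. Let $\gamma_p(h,\eps)$ be the infimum of $\max_AE_{h,\eps}$ over all such $A$ with $\lambda^p\ne0$. These are the min-max values of \cite{GG}; truncation and smoothing show that, for small $\eps$, using $X$ in place of $W^{1,2}$ does not change them. We need two known results.
\begin{enumerate}
\item[(A)] \cite{Dey}: $\gamma_p(h,\eps)\to\omega_p(h)$ as $\eps\to0$.
\item[(B)] \cite{HT,TW,Gu,Ga}: Let $u_i$ be critical points of $E_{h,\eps_i}$, where $\eps_i\to0$. Suppose that $|u_i|\le1$, that $u_i$ has Morse index at most $p$, and that the energies converge to $\ell>0$. Then, along a subsequence, there is $V\in\cM(h,\ell,p)$ of mass $\ell$ such that $|u_i|\to1$ locally uniformly off $\spt V$.
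\end{enumerate}

We begin with the estimate that does not depend on the number of traps.

\begin{lemma}\label{lem:moments}
There is $C_1=C_1(M,g)$ such that, for each $a\ge1$, some positive integer $k=k(a)\le C_1a$ has the following property. For any finite collection of screens $Z_j$, there is an odd continuous map $\Psi:X\to\R^k$ such that $\Psi(u)\ne0$ whenever both of the following hold:
\begin{itemize}
\item $|u|>\frac14$ on one of the $Z_j$,
\item $E_{h,\eps}(u)\le a+1$ for some $\eps>0$ and some metric $\frac12g\le h\le2g$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\theta_j(u)=\max\{0,\min_{Z_j}u-\frac14\}$. For each box $\beta$, define a signed measure on $\R$ by
\[ \mu_\beta(u)=\sum_j\big(\theta_j(u)-\theta_j(-u)\big)\,\delta_{\tau(Z_j)}, \]
where the sum is over the screens of that box. A screen with $\theta_j(u)>0$ is disjoint from any screen with $\theta_l(-u)>0$. By Lemma \ref{lem:order}, positive and negative terms therefore never cancel. So if $|u|>\frac14$ on some screen, then some $\mu_\beta(u)$ is nonzero.

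Suppose the atoms of $\mu_\beta(u)$ change sign $m$ times. Then there are $m+1$ screens of increasing height on which $u$ is alternately greater than $\frac14$ and less than $-\frac14$. Consecutive ones are disjoint. By Lemma \ref{lem:order}, $u$ crosses $[-\frac14,\frac14]$ at least $m$ times on every vertical segment. Integrating over $D^n$ gives
\[ E_{h,\eps}(u)\ge\frac1\sigma\int_M\sqrt{2W(u)}\,|\nabla u|_h\,d\mathrm{vol}_h\ge c_0m, \]
where $c_0>0$ depends only on $g$ and the boxes. So $m\le d:=\lfloor(a+1)/c_0\rfloor$, and some polynomial of degree at most $d$ has the sign of $\mu_\beta(u)$ at every atom. Hence the moments $\int t^i\,d\mu_\beta(u)$, $0\le i\le d$, cannot all vanish unless $\mu_\beta(u)=0$. Let $\Psi$ list these moments for all boxes.
\end{proof}

For the rest of this section and the next, we fix the following data.
\begin{itemize}
\item A large integer $P$. We put $a=2^{n/2}\omega_P(g)$ and $k=k(a)$. By the Weyl law, $k\le CP^{1/(n+1)}$. We assume that $a\ge1$ and $k<P/2$.
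\item Small concentric closed geodesic balls $B'\subset\Int B$, and a smooth function $0\le\varphi\le1$ that is supported in $B$ and equals $1$ on $B'$. For a metric $h$ and $s\in I:=[0,\frac1{10}]$, we put $h^s=e^{-2s\varphi}h$.
\item The set $\cR$ of smooth metrics with $\frac34g<h<2g$. If $h\in\cR$, then $\frac12g\le h^s\le2g$ and $\omega_P(h^s)\le a$.
\end{itemize}
The parameter $s$ is needed only for Theorem \ref{thm:count}.

By the compactness theorem of \cite{Mod} and the relative isoperimetric inequality, for small $\eps$ the energy in $B'$ of a function with $\int_{B'}u\,d\mathrm{vol}_g=0$ has a positive lower bound. On $B'$, the energy density for $h^s$ is at most $e^{-(n-1)s}$ times the one for $h$. So there is $\kappa>0$, depending only on $g$ and $B'$, such that for small $\eps$,
\begin{equation}\label{eq:drop}
\int_{B'}u\,d\mathrm{vol}_g=0\quad\Longrightarrow\quad E_{h^s,\eps}(u)\le E_{h,\eps}(u)-\kappa s\qquad(h\in\cR,\ s\in I).
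\end{equation}

\begin{definition}[Forced collections]\label{def:forced}
A finite collection $\cZ$ of compact subsets of $M$ is \emph{forced} for $h\in\cR$ if there are functions $\ell_p:I\to\R$, for $k<p\le P$, such that for all $s\in I$:
\begin{enumerate}
\item $\omega_{p-k}(h^s)\le\ell_p(s)\le\omega_p(h^s)$,
\item $\ell_p$ is Lipschitz with constant $(n+1)(a+1)$,
\item $\ell_p(s)\le\ell_{p+1}(0)-\kappa s$ if $p<P$,
\item some $V\in\cM(h^s,a,p)$ has mass $\ell_p(s)$, and its support meets every member of $\cZ$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:traps}
Let $h\in\cR$. Every finite collection of traps for $h$ that are disjoint from $B$ is forced for $h$.
\end{theorem}

Let $D_j$ be the traps. Choose a screen $Z_j\subset\Int D_j$ for each $j$, and let $\Psi$ be given by Lemma \ref{lem:moments}.

\begin{lemma}\label{lem:sub}
For small $\eps$ there are smooth functions $v_j=v_{j,\eps}$ satisfying
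\begin{itemize}
\item $\eps^2\Delta_{h^s}v_j>W'(v_j)$ on $M$, for all $s\in I$,
\item $v_j>\frac14$ on $Z_j$,
\item $v_j<-1$ outside any given neighborhood of $D_j$, once $\eps$ is small enough.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\rho$ be a smooth function that is positive in $\Int D_j$, negative outside $D_j$, and equal to the signed distance near $\partial D_j$. Strict mean concavity means that $\Delta\rho\ge c>0$ near $\partial D_j$. Let $q(t)=\tanh(t/\sqrt2)$, so that $q''=W'(q)$. Since $q'>0$ and $W''(\pm1)>0$, there is $b>0$ for which $cq'+bW''(q)$ has a positive lower bound on $\R$.

Put $v_j=q(\rho/\eps)-b\eps$. Then
\[ \eps^2\Delta v_j-W'(v_j)=q''\,(|\nabla\rho|^2-1)+\eps\big(q'\Delta\rho+bW''(q)\big)+O(\eps^2). \]
Near $\partial D_j$ this is positive by the choice of $b$. Elsewhere $q'$ and $q''$ are exponentially small, and the term $\eps bW''(q)$ dominates. The other two properties are clear.
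\end{proof}

Define the closed symmetric set
\[ Y=\bigcup_j\big(\{u\in X: u\ge v_j\}\cup\{u\in X:-u\ge v_j\}\big). \]
By Lemma \ref{lem:moments}, $\Psi$ does not vanish on $Y\cap\{E_{h^s,\eps}\le a+1\}$.

Let $A\subset X\setminus\{0\}$ be compact and symmetric, with $\Psi\ne0$ on $A\cap Y$. Then $\Psi$ is a section of the sum of $k$ copies of the real line bundle over $\bar A$ with class $\lambda$, and it has no zeros on $\bar A\cap\bar Y$. It therefore defines a relative Euler class
\[ \xi\in H^k(\bar A,\bar A\cap\bar Y)=H^k_c(\bar A\setminus\bar Y). \]
This class is natural under inclusions and maps to $\lambda^k\in H^k(\bar A)$. We call $A$ \emph{$p$-admissible} if $\lambda^{p-k}\xi\ne0$, and we put
\[ c_p(s)=\inf\big\{\max_AE_{h^s,\eps}\ :\ A\text{ is $p$-admissible}\big\},\qquad k<p\le P. \]
Take $\eps$ so small that $\gamma_P(h^s,\eps)<a+1<E_{h^s,\eps}(0)$ for all $s\in I$. A compact symmetric subset of $\{E_{h^s,\eps}\le a+1\}$ with $\lambda^p\neq0$ is $p$-admissible, and a $p$-admissible set has $\lambda^{p-k}\ne0$. Thus
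\begin{equation}\label{eq:sandwich}
\gamma_{p-k}(h^s,\eps)\le c_p(s)\le\gamma_p(h^s,\eps).
\end{equation}

\begin{lemma}\label{lem:critical}
There is a critical point $u$ of $E_{h^s,\eps}$, with $|u|\le1$, energy $c_p(s)$ and Morse index at most $p$, that is not in the interior of $Y$.
\end{lemma}
\begin{proof}
We first perturb the energy to $E^\zeta(u)=E_{h^s,\eps}(u)+\int\zeta u^2$, where $\zeta$ is a small positive H\"older function. Let $u\ne0$ be a critical point. A null vector of the Hessian that is orthogonal to $\zeta'u$ for every $\zeta'$ vanishes on an open set, and hence everywhere. By the Sard--Smale theorem, we may therefore choose $\zeta$ arbitrarily small so that all nonzero critical points are nondegenerate.

Let $c$ be the infimum of $\max_AE^\zeta$ over $p$-admissible sets. Then $c\to c_p(s)$ as $\zeta\to0$. It is enough to find a critical point of $E^\zeta$ outside $Y$ with energy $c$ and index $p$. Indeed, such a point satisfies $|u|\le1$, so elliptic estimates allow us to let $\zeta\to0$.

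Let $\cF_t$ be the negative $L^2$ gradient flow of $E^\zeta$. It is an odd semiflow on $X$, and orbits of compact sets are precompact. For small $\zeta$ the $v_j$ are still strict subsolutions. By the maximum principle, $\cF_t(Y)\subset Y$, and every critical point in $Y$ is an interior point of $Y$.

There are finitely many critical points with $E^\zeta\le a+1$. The unstable manifold $W^u(u)$ of each is an embedded manifold whose dimension is the index of $u$ \cite[\S6.1]{He}. For $b\le a+1$, let $\cA^b$ be the union of the unstable manifolds of the critical points with $E^\zeta\le b$. This is the largest compact invariant subset of $\{E^\zeta\le b\}$.

Let $A$ be $p$-admissible with $\max_AE^\zeta\le b\le a+1$, and let $A_T$ be the closure of $\bigcup_{t\ge T}\cF_t(A)$. These sets lie in $\{E_{h^s,\eps}\le a+1\}$, so $\xi$ is defined on them. As maps of pairs $(A,A\cap Y)\to(A_0,A_0\cap Y)$, the inclusion and $\cF_T$ are homotopic through odd maps. Since $\cF_T(A)\subset A_T$, each $A_T$ is $p$-admissible. By the continuity of \v{C}ech cohomology, so is the invariant set $\bigcap_TA_T$. Hence $\cA^b$ is $p$-admissible. Taking $b$ slightly above $c$, we conclude that $\cA^c$ is $p$-admissible.

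Let $\cA'$ be the union of the unstable manifolds of the critical points with $E^\zeta<c$. By the definition of $c$, the class $\lambda^{p-k}\xi$ vanishes on $\cA'$. The exact sequence for cohomology with compact supports gives
\[ H^p_c\big(\bar\cA^c\setminus(\bar\cA'\cup\bar Y)\big)\ne0. \]
This space is the topological disjoint union of the sets $W^u(u)\setminus Y$, with one $u$ from each pair $\pm u$ of critical points of energy $c$.

If $u\in Y$, then $W^u(u)\subset Y$, because $u$ is an interior point and $Y$ is forward invariant. If $u\notin Y$, then $W^u(u)\setminus Y$ is an open neighborhood of $u$ in $W^u(u)$ that is invariant under the backward flow. This flow carries each compact subset into a small disk around $u$, so $W^u(u)\setminus Y$ is a contractible manifold. By Poincar\'e duality, its cohomology with compact supports is concentrated in the degree equal to its dimension. Therefore some critical point $u\notin Y$ of energy $c$ has index $p$.
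\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:traps}]
The admissible sets do not depend on $s$, and $E_{h^s,\eps}\le e^{(n+1)|s-s'|}E_{h^{s'},\eps}$. So $c_p$ is Lipschitz with constant $(n+1)(a+1)$. Along a sequence $\eps\to0$, the functions $c_p$ converge uniformly to functions $\ell_p$ satisfying (2). Property (1) follows from \eqref{eq:sandwich} and (A).

For (3), let $A$ be $(p+1)$-admissible, and let $A'=\{u\in A:\int_{B'}u\,d\mathrm{vol}_g=0\}$. Suppose $\lambda^{p-k}\xi$ vanishes on $A'$. Then it comes from $H^p_c(\bar A\setminus(\bar A'\cup\bar Y))$. The double cover is trivial over $\bar A\setminus\bar A'$, so $\lambda^{p+1-k}\xi=0$ on $A$, a contradiction. Thus $A'$ is $p$-admissible, and \eqref{eq:drop} gives $c_p(s)\le c_{p+1}(0)-\kappa s$.

For (4), apply (B) to the solutions $u_\eps$ of Lemma \ref{lem:critical}. We obtain $V\in\cM(h^s,a,p)$ of mass $\ell_p(s)$. Suppose $\spt V$ misses $D_j$. After a change of sign, $u_\eps\ge\frac34$ on a fixed connected neighborhood of $D_j$ for small $\eps$. Outside this neighborhood, $v_j<-1\le u_\eps$. If $v_j-u_\eps$ had a nonnegative maximum, then $v_j\ge u_\eps\ge\frac34$ at the maximum point. Since $W'$ is increasing on $[\frac34,\infty)$, at that point
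\[ 0\ge\eps^2\Delta(v_j-u_\eps)>W'(v_j)-W'(u_\eps)\ge0, \]
which is absurd. So $u_\eps>v_j$ on $M$, and $u_\eps$ is an interior point of $Y$. This contradicts Lemma \ref{lem:critical}.
\end{proof}

\section{Crossing Stable Hypersurfaces}\label{sec:cross}
We now create traps by perturbing the metric, and then remove the perturbation. We use two properties of forced collections.

\begin{lemma}\label{lem:closed}
Let $h,h_i\in\cR$.
\begin{enumerate}
\item[(a)] Suppose $h_i\to h$ as in Lemma \ref{lem:compact}, with $T\cap B=\varnothing$ in case (ii). If $\{Z_1^i,\dots,Z_r^i\}$ is forced for $h_i$, and $Z_j^i\to Z_j$ in the Hausdorff distance, then $\{Z_1,\dots,Z_r\}$ is forced for $h$.
\item[(b)] Let $\cZ$ be forced for $h$, and let $Z$ be compact. Suppose that, for all $s\in I$, every $V\in\cM(h^s,a,P)$ that meets all members of $\cZ$ also meets $Z$. Then $\cZ\cup\{Z\}$ is forced for $h$.
\end{enumerate}
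\end{lemma}
\begin{proof}
Part (a) follows from the Arzel\`a--Ascoli theorem, the $C^0$ continuity of $\omega_p$ in the metric, and Lemma \ref{lem:compact} applied for each $s$. Part (b) is immediate from the definition.
\end{proof}

\begin{definition}[Collars]
A \emph{collar} for $h$ is a pair $Q\subset U$ of closed tubular neighborhoods of a wall $S$ of $(M,g)$ such that
\begin{itemize}
\item $U$ is thin and disjoint from $B$,
\item $\partial Q$ is strictly mean convex for $h$,
\item $\partial Q$ and $\partial U$ have a common component $\partial_+U$.
\end{itemize}
\end{definition}

We do not require $S$ to be minimal for $h$. So being a collar, like being a trap, is a $C^1$ open condition on $h$. This lets us treat intersecting collars one at a time.

\begin{lemma}\label{lem:outer}
Let $(Q,U)$ be a collar for a bumpy metric $h$. There is a relatively open set $\Omega\subset Q$ with $\Omega\cap\partial Q=\partial_+U$ satisfying the following.
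\begin{enumerate}
\item $\Omega$ misses every connected $h$-minimal hypersurface in $\Int U$ of area at most $a$ and index at most $P$.
\item The metric completion of $\Omega$ is a compact manifold with boundary $\partial_+U\sqcup T$. Here $T$ is a nonempty, two-sided, strictly stable minimal immersion with embedded image.
\item Every hypersurface $T'\subset\Omega$ obtained by pushing $T$ slightly inwards contains a screen.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\partial Q$ is strictly mean convex, the homology class of $S$ in $Q$ contains a smooth $h$-area minimizer $S_0\subset\Int Q$. By Lemma \ref{lem:compact}, there are finitely many hypersurfaces as in (1). Let $F$ be their union with $S_0$. Then $F\cap\partial_+U=\varnothing$, and distinct connected hypersurfaces in this family intersect in $\cH^n$-null sets.

For a set $\Omega\subset Q$ of finite perimeter, let $\cP(\Omega)$ be the sum of its perimeter in $\Int Q\setminus F$, the areas of its traces on both sides of $F$, and the area of the trace of $Q\setminus\Omega$ on $\partial_+U$.

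Let $N$ be a small ball around a point of $F\cap\Int Q$. Each hypersurface of the family that meets $N$ divides it into two halves, and each half minimizes perimeter in $N$. The part of $\cP(\Omega)$ in $N$ is $\sum_K\Per(\Omega\cap K;N)$, where $K$ runs over the intersections of one half for each hypersurface. So $\cP$ is lower semicontinuous, and it has a minimizer $\Omega$.

We may assume that $\Omega$ lies in the component of $Q\setminus F$ containing $\partial_+U$. If $\partial Q$ has a second component, then $S_0$ separates it from $\Omega$. By strict mean convexity, $\Omega$ contains a neighborhood of $\partial_+U$ in $Q$.

Each $\Omega\cap K$ minimizes perimeter in $N$ among subsets of $K$. Let $G$ be an arbitrary compactly supported modification of $\Omega\cap K$, and let $H\supset K$ be one of the halves. We have
\[ \Per(G\cap H)+\Per(G\cup H)\le\Per(G)+\Per(H),\qquad\Per(H)\le\Per(G\cup H), \]
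so $\Per(G\cap H)\le\Per(G)$. Repeating this gives $\Per(G\cap K)\le\Per(G)$. Thus $\Omega\cap K$ minimizes perimeter in $N$ with no constraint, and its boundary is smooth and minimal. The same holds for $\Omega$ away from $F$.

So we may take $\Omega$ relatively open and disjoint from $F$, which gives (1), and its completion has boundary $\partial_+U\sqcup T$ with $T$ a smooth minimal immersion. We have $T\ne\varnothing$ because $\Omega$ misses $S_0$. The sheets of $T$ do not cross, so its image is embedded by the maximum principle. Pushing $T$ into $\Omega$ cannot decrease $\cP$. Since first eigenfunctions have a sign, $T$ is stable, and it is strictly stable because $h$ is bumpy. This proves (2).

For (3), let $\alpha$ be a path that crosses the layer of Definition \ref{def:thin}. Its endpoints are outside $U$, and its mod $2$ intersection number with $S$ is one. So it meets every cycle homologous to $S$ in $U$. If $S$ is two-sided, then $T'$ is such a cycle, since it is homologous to $\partial_+U$. If $S$ is one-sided, then $\partial U=\partial_+U$, and $\alpha$ meets $S_0$. In this case $T'$ separates $S_0$ from $\partial U$, so again $\alpha$ meets $T'$. Hence the part of $T'$ in the layer separates the bottom of the box from the top, and one of its components is a screen.
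\end{proof}

\begin{theorem}\label{thm:collars}
Let $h\in\cR$. Let $\cD$ be a finite collection of traps for $h$ that are disjoint from $B$, and let $(Q_1,U_1),\dots,(Q_r,U_r)$ be collars for $h$. Then $\cD\cup\{\partial U_1,\dots,\partial U_r\}$ is forced for $h$.
\end{theorem}
\begin{proof}
We use induction on $r$, for all $h$ and $\cD$ simultaneously. The case $r=0$ is Theorem \ref{thm:traps}. For $r\ge1$, put $\cZ=\cD\cup\{\partial U_1,\dots,\partial U_{r-1}\}$. By Lemma \ref{lem:closed}(a), we may assume that $h$ is bumpy. Let $\Omega$ and $T$ be given by Lemma \ref{lem:outer} for $(Q_r,U_r)$.

\emph{Step 1: a slab of minimal leaves.} Push each component of $T$ into $\Omega$ along its first eigenfunction, and follow the normal trajectories of the resulting foliation. We obtain coordinates $T\times(0,\delta]\subset\Omega\cap\Int U_r$, smooth up to $t=0$, in which $h=h_t+\rho^2dt^2$. The mean curvature $H=\operatorname{div}(\rho^{-1}\partial_t)$ of $T_t=T\times\{t\}$ vanishes at $t=0$. By strict stability, it is positive for $0<t\le\delta$ if $\delta$ is small.

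Fix cutoff functions $\chi_1,\chi_2:[0,\infty)\to[0,1]$, with $\chi_1=0$ on $[0,\frac12]$ and $\chi_1=1$ on $[1,\infty)$, and with $\chi_2=1$ on $[0,2]$ and $\chi_2=0$ on $[3,\infty)$. For small $L>0$, put
\[ f_L(x,t)=\frac1n\,\chi_1(t/L)\int_t^\delta\chi_2(t'/L)\,(\rho H)(x,t')\,dt',\qquad h_L=e^{2f_L}h. \]
The function $f_L$ is supported in $T\times[L/2,3L]$. Since $H$ is smooth and vanishes at $t=0$, we have $\|f_L\|_{C^1}=O(L)$ and $\|f_L\|_{C^2}=O(1)$. For $t\ge L$, the mean curvature of $T_t$ for $h_L$ is
\[ e^{-f_L}\big(H+n\rho^{-1}\partial_tf_L\big)=e^{-f_L}\big(1-\chi_2(t/L)\big)H. \]
It vanishes for $t\in[L,2L]$ and is nonnegative for $t\in[L,\delta]$. For small $L$, we have $h_L\in\cR$, and the given traps and collars are traps and collars for $h_L$.

\emph{Step 2: traps in the slab.} Let $a_0>0$ be a lower bound for the $h_L$-areas of the components of the $T_t$, and fix an integer $J>a/a_0$. Choose disjoint intervals $[t_l-d,t_l+d]\subset(L,2L)$ for $1\le l\le J$. By Lemma \ref{lem:outer}(3), some component $N_l\times\{t_l\}$ of $T_{t_l}$ contains a screen. Put $D_l'=N_l\times[t_l-d,t_l+d]$.

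Let $\psi$ be a smooth function equal to $-(t-t_l)^2$ near each $D_l'$. For all small $\eta>0$, each $D_l'$ is a trap for $e^{2\eta\psi}h_L$. By the inductive hypothesis, $\cZ\cup\{D_1',\dots,D_J'\}$ is forced for this metric. Letting $\eta\to0$, we see that it is forced for $h_L$.

\emph{Step 3: leaving the slab.} Suppose $V\in\cM(h_L^s,a,P)$ meets every $D_l'$ but misses $T_\delta$. Note that $h_L^s=h_L$ on $U_r$. Let $\Sigma$ be a component of $\spt V$ that meets $D_l'$. The maximum of $t$ on $\Sigma\cap(T\times[L,\delta])$ lies in $(L,\delta)$. By the strong maximum principle, $\Sigma$ is a component of a leaf, so $\Sigma\subset D_l'$. Thus $V$ has mass at least $Ja_0>a$, a contradiction.

By Lemma \ref{lem:closed}(b), $\cZ\cup\{T_\delta\}$ is forced for $h_L$. We now let $L\to0$. Case (ii) of Lemma \ref{lem:compact} applies, so $\cZ\cup\{T_\delta\}$ is forced for $h$.

\emph{Step 4: leaving the collar.} Suppose $V\in\cM(h^s,a,P)$ meets $T_\delta\subset\Omega\cap\Int U_r$. By Lemma \ref{lem:outer}(1), a component of $\spt V$ that meets $T_\delta$ is not contained in $\Int U_r$. So it meets $\partial U_r$. Lemma \ref{lem:closed}(b) completes the induction.
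\end{proof}

We return to the metric $g$, whose walls may be degenerate.

\begin{corollary}\label{cor:walls}
Let $S_1,\dots,S_r$ be walls that are disjoint from $B$. For each $j$, let $Z_j$ be either
\begin{itemize}
\item the wall $S_j$, or
\item the boundary of a thin tubular neighborhood $U_j$ of $S_j$ that is disjoint from $B$ and has a strictly mean convex boundary component.
\end{itemize}
Then $\{Z_1,\dots,Z_r\}$ is forced for $g$.
\end{corollary}
\begin{proof}
We make the walls strictly stable by a conformal change, as in \cite{IMN}. For each distinct wall in the list, take a smooth function that equals the squared distance near the wall and is positive elsewhere. Let $\psi$ be the product of these functions, and let $g_\eta=e^{2\eta\psi}g$. Each $S_j$ is minimal for $g_\eta$, and $\nabla^2\psi(\nu,\nu)>0$ almost everywhere on $S_j$. So its sides are strictly stable for $\eta>0$. Hence $S_j$ has arbitrarily small tubular neighborhoods with strictly mean convex boundary for $g_\eta$.

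In the first case, we take such a neighborhood as both $Q_j$ and $U_j$, and we let it shrink to $S_j$ as $\eta\to0$. In the second case, we keep $U_j$ and its strictly mean convex boundary component $\partial_+U_j$. If $S_j$ is one-sided, we put $Q_j=U_j$. Otherwise, $Q_j$ is bounded by $\partial_+U_j$ and by a strictly mean convex leaf on the other side of $S_j$. These are collars for $g_\eta$ when $\eta$ is small. Apply Theorem \ref{thm:collars}, and let $\eta\to0$ using Lemma \ref{lem:closed}(a).
\end{proof}

\section{Existence of Unavoidable Hypersurfaces}\label{sec:exist}

\begin{definition}
A minimal hypersurface in $(M,g)$ is \emph{unavoidable} if it is connected, meets every minimal hypersurface, and has no contracting side.
\end{definition}

We prove Theorems \ref{thm:main} and \ref{thm:count} with unavoidable hypersurfaces.

\subsection{Examples}
Two examples explain the hypotheses of Theorem \ref{thm:main}.

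\begin{example}[Many parameters are needed]
Let $M=S^n\times(\R/L\Z)$ with the product metric and $L$ large. Every slice is minimal. By the monotonicity formula, a minimal hypersurface that meets all slices has area at least $c(n)L$. On the other hand, zero sets of trigonometric polynomials give $\omega_p\le(p+1)\cH^n(S^n)$. So the conclusion of Theorem \ref{thm:main} requires $p$ to be at least of order $L$.
\end{example}

\begin{example}[Completeness is not enough]
Give $\R\times S^n$ the metric $dt^2+f(t)^2g_{S^n}$. Assume that $f:\R\to(1,2)$ has bounded derivatives, that $f'\ge0$, and that $f'$ has exactly two zeros. The geometry is bounded, so complete minimal hypersurfaces of finite area are closed. By the maximum principle, the only connected ones are two disjoint slices.
\end{example}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:count}}
Fix $P$, $a$ and $k$ as in \S\ref{sec:traps}. They do not depend on the ball $B$, which we choose later. Let $\cM=\cM(g,a,P)$, and let $\mathcal N\subset\cM$ be the set of varifolds whose support is not unavoidable.

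\begin{lemma}\label{lem:witness}
For each $V\in\mathcal N$ there is a wall $S$ satisfying
\begin{itemize}
\item $\cH^n(S)\le2a$,
\item $S$ is a component of $\spt V$ or is disjoint from $\spt V$,
\item some side of $S$ is contracting, or has minimal leaves $S_t$ with $t>0$ arbitrarily small.
\end{itemize}
\end{lemma}
\begin{proof}
If a component of $\spt V$ has a contracting side, we take that component. Otherwise we can form a disconnected minimal hypersurface $F$, which is either $\spt V$ or the union of $\spt V$ with a disjoint minimal hypersurface. Since $M$ is connected, some component of $M\setminus F$ has a metric completion $R$ with at least two boundary components, one of which lies over $\spt V$.

This boundary component has area at most $2a$ and is nonzero in $H_n(R)$. We minimize area in its homology class, using $\partial R$ as a barrier. Each component of the minimizer is two-sided in $R$, and it is either interior or a component of $\partial R$. Let $S$ be the image in $M$ of one component. Then $S$ is a wall with the first two properties, and on one side $\hat S$ the leaves satisfy $\cH^n(S_t)\ge\cH^n(\hat S)$. If no leaf with small $t$ is minimal, then their mean curvatures all have the same sign, and the area inequality shows that this side is contracting.
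\end{proof}

\begin{lemma}\label{lem:Ncompact}
The set $\mathcal N$ is compact.
\end{lemma}
\begin{proof}
The set $\cM$ is compact by Lemma \ref{lem:compact}. Suppose that $V_i\in\mathcal N$ converge to $V$, and that $\Sigma=\spt V$ is unavoidable. Let $S_i$ be the walls given by Lemma \ref{lem:witness}. By Lemma \ref{lem:curv} and the area bound, a subsequence of their sides converges smoothly to a connected two-sided stable immersion $\hat S$. Its image $S$ is embedded by the maximum principle, so $S$ meets $\Sigma$.

Suppose $S\ne\Sigma$. By the maximum principle, $S$ has points on both local sides of $\Sigma$ near each point of $S\cap\Sigma$. In particular, $S\cap\Sigma$ is infinite, so it contains a point near which $V_i$ converges graphically. Near this point, a sheet of $S_i$ crosses a sheet of $\spt V_i$ for large $i$. This is impossible, since $S_i\cup\spt V_i$ is embedded.

So $S=\Sigma$. Write the side of $S_i$ as the graph of a function $w_i\to0$ over $\hat S$. If $w_i\not\equiv0$ for infinitely many $i$, then $w_i/\max|w_i|$ subconverges to a nonzero Jacobi field. By stability this field has no zeros. Then $S_i\cap\Sigma=\varnothing$ for some $i$, which is impossible. Hence $S_i=\Sigma$ for large $i$. But the third property in Lemma \ref{lem:witness} fails for an unavoidable hypersurface.
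\end{proof}

\begin{lemma}\label{lem:cover}
Let $x_0\in M$ lie on no wall that has a contracting side. There is a finite collection $\cZ$ of compact sets such that
\begin{itemize}
\item every $V\in\cM$ that meets all members of $\cZ$ has unavoidable support,
\item $\cZ$ is forced for $g$ whenever $B$ is a sufficiently small ball around $x_0$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $V\in\mathcal N$, and let $S$ be given by Lemma \ref{lem:witness}. We choose a compact set $Z_V$ that is disjoint from $\spt V$.

If $S$ has a contracting side, then $x_0\notin S$. Let $U$ be a small tubular neighborhood of $S$ that is bounded on that side by a leaf. We may assume that $U$ is thin, that $x_0\notin U$, and that $\partial U$ misses $\spt V$. Put $Z_V=\partial U$.

Otherwise, two minimal leaves near $S$ bound a closed slab that misses $\spt V\cup\{x_0\}$. Minimizing area in the homology class of a leaf produces a wall in this slab. Let $Z_V$ be that wall.

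Convergence in $\cM$ implies Hausdorff convergence of supports, so the varifolds that miss $Z_V$ form a neighborhood of $V$. By Lemma \ref{lem:Ncompact}, finitely many of these neighborhoods cover $\mathcal N$. Let $\cZ$ consist of the corresponding sets $Z_V$. The first property holds by construction, and the second is Corollary \ref{cor:walls}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $P=p$. By Lemma \ref{lem:countable}, there is a point $x_0$ to which Lemma \ref{lem:cover} applies. Definition \ref{def:forced} with $s=0$ gives $V\in\cM(g,a,p)$ that meets every member of $\cZ$ and has mass between $\omega_{p-k}(g)$ and $\omega_p(g)$. Its support $\Sigma_p$ is unavoidable, so $V=m_p|\Sigma_p|$ for some integer $m_p$. Since $k\le Cp^{1/(n+1)}$, the Weyl law gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Let $P$ be the largest integer with $\omega_P(g)\le A$. By the Weyl law, $P\ge c_1A^{n+1}$ for large $A$. We may assume that the number $N$ of unavoidable hypersurfaces of area at most $A$ is finite. Let $\Lambda$ be the set of positive integer multiples of their areas that do not exceed $A$. The monotonicity formula gives a lower bound $a_*>0$ for the area of a minimal hypersurface, so $\#\Lambda\le NA/a_*$.

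By Lemma \ref{lem:countable}, we can choose $x_0$ outside these $N$ hypersurfaces and outside all walls with a contracting side. Let $\cZ$ be given by Lemma \ref{lem:cover}, and choose $B$ so small that it also misses the $N$ hypersurfaces. Let $\ell_p$ and $V_p(s)$ be the functions and varifolds of Definition \ref{def:forced}. Since $g^s\le g$, we have $\ell_p(s)\le A$.

Every limit of $V_p(s)$ as $s\to0$ lies in $\cM$, has mass at most $A$, and meets all members of $\cZ$. Its support is therefore one of the $N$ hypersurfaces. So $V_p(s)$ misses $B$ for all small $s$. For these $s$, $V_p(s)$ itself lies in $\cM$, its support is unavoidable, and $\ell_p(s)\in\Lambda$. By continuity, $\ell_p$ is constant near $s=0$. Property (3) of Definition \ref{def:forced} now gives $\ell_p(0)<\ell_{p+1}(0)$.

Thus $\ell_{k+1}(0)<\dots<\ell_P(0)$ are distinct elements of $\Lambda$. Counting as in \cite{MN}, we obtain
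\[ \frac{NA}{a_*}\ge P-k\ge\frac P2\ge\frac{c_1}2A^{n+1}.\qedhere \]
\end{proof}

\subsection{Proof of Corollary \ref{cor:loc}}
Let $\Sigma$ be unavoidable. No leaf on a side of $\Sigma$ is minimal, and no side is contracting. So the mean curvature vectors of the leaves point strictly away from $\Sigma$. Hence each compact subset of $M\setminus\Sigma$ lies in the interior of a compact domain $R\subset M\setminus\Sigma$ with strictly mean convex boundary. No such $R$ contains a minimal hypersurface.

If the span of a nontrivial family missed $\Sigma$, the family would be nontrivial in some such $R$, because restricting to a subdomain does not decrease the width. By \cite[Theorem 3.4]{St}, a compact manifold with strictly mean convex boundary that carries a nontrivial family contains a minimal hypersurface. This proves the first assertion.

By White's theorem \cite[\S2]{W2}, a compact manifold of dimension at most $7$ with strictly mean convex boundary that contains a nonzero stationary varifold of codimension one also contains a smooth closed embedded minimal hypersurface. This proves the second assertion.

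Finally, a nonzero class in $H_n(R)$ would contain an area minimizing hypersurface in $\Int R$. So $H_n(M\setminus\Sigma)=0$. By Lefschetz duality, $H^1(M,\Sigma)=0$. Hence $H_1(M,\Sigma)=0$, and $H_1(\Sigma)\to H_1(M)$ is surjective.\qed

\end{document}
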